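\documentclass[11pt]{amsart}
\usepackage[a4paper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}

\title{A sharp interpolation theorem for finite schemes}
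\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Hilbert functions of finite schemes embedded generically in projective space. As a consequence, we find in every dimension and degree the least length of such a scheme that fails to impose independent conditions, and we obtain the sharp volume threshold for symplectic embeddings of ellipsoids and concave toric domains into a ball.
\end{abstract}

\maketitle
{\hypersetup{linkcolor=black}\tableofcontents}

\section{Introduction}
Let $k$ be an algebraically closed field of characteristic zero, let $n\ge 2$, and let $Z$ be a finite $k$-scheme of length $\ell\ge1$ that can be embedded in $\PP^n$. The subschemes of $\PP^n$ isomorphic to $Z$ form an irreducible family. Let
\[H_Z(d)\]
be the number of conditions that a general member of this family imposes on forms of degree $d$. We say that $Z$ \emph{imposes independent conditions in degree $d$} if $H_Z(d)=\ell$, and we put
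\[\reg(Z)\coloneqq 1+\min\{d: H_Z(d)=\ell\}.\]
This is the Castelnuovo--Mumford regularity of the ideal of a general member. For example, if $Z$ is a union of fat points of multiplicities $m_1,\ldots,m_s$, then $H_Z$ is the Hilbert function of $s$ general points with these multiplicities.

Counting forms shows that $\reg(Z)$ is at least of order $\ell^{1/n}$, whereas a special embedding can have regularity $\ell$. Even a general embedding can fail to impose independent conditions long before the count predicts it. Two fat points with $m_1+m_2=d+2$ meet the line joining them in a scheme of length $d+2$, so they fail in degree $d$. When $|m_1-m_2|\le1$, their length is
\begin{equation}\label{eq:b}
b(n,d)\coloneqq\binom{n+\lceil d/2\rceil}{n}+\binom{n+\lfloor d/2\rfloor}{n}.
\end{equation}
For large $d$ this is about $2^{1-n}$ times the dimension of the space of forms. The problem we solve is to find the least length at which a failure can occur.

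For fat points in the plane the answer is due to Andr\'e Hirschowitz \cite{Hi}: they impose independent conditions whenever $\ell<\lfloor (d+3)^2/4\rfloor=b(2,d)$. The construction of curves with prescribed singularities requires more general schemes \cite{GLS}. For this purpose Eugenii Shustin \cite{Sh} treated arbitrary finite schemes in the plane, general in their isomorphism class, and bounded $\reg(Z)$ by $\frac{4}{\sqrt3}\sqrt{\ell}$ up to an additive constant. He observed that the coefficient cannot be less than $2$, left the gap between $2$ and $4/\sqrt3$ open, and pointed to the same problem for $n\ge3$.

In higher dimensions, exact answers are known for double points \cite{AH95}, for curvilinear schemes \cite{CM}, and for fat points of bounded multiplicity in sufficiently large degree \cite{AH00}. For fat points of arbitrary multiplicities there are the Segre bounds of \cite{CTV,NT}, which grow linearly with $\sum m_i$. We know of no published bound of order $\ell^{1/n}$ for arbitrary schemes when $n\ge3$.

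We answer the question by describing all the functions $H_Z$ combinatorially.

\begin{df}\label{df:staircase}
A \emph{staircase} is a nonempty finite set $E$ of monomials in $x_1,\ldots,x_n$ whose complement spans an ideal $T_E$. It is \emph{steep} if a monomial of $T_E$ stays in $T_E$ under each of the following moves:
\begin{itemize}
\item replacing one factor $x_i$ by $x_j$, where $j<i$;
\item replacing one factor $x_i$ by $x_n^2$.
\end{itemize}
We write $H_E(d)$ for the number of monomials in $E$ of degree at most $d$.
\end{df}

The first move is the usual one for generic initial ideals, and by itself it places no restriction on the Hilbert function. The second move is the one that detects a general embedding.

\begin{ex}
The table lists three staircases with six elements in the variables $x=x_1$ and $y=x_2$, each with a subscheme of $\PP^2$ having the same Hilbert function.
\begin{center}
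\begin{tabular}{|c|c|c|c|}
\hline
$T_E$ & $H_E(0),H_E(1),\ldots$ & steep & subscheme\\
\hline
$(x,y)^3$ & $1,3,6,6,6$ & yes & six general points\\
$(x^2,xy^2,y^4)$ & $1,3,5,6,6$ & yes & two double points\\
$(x^2,xy,y^5)$ & $1,3,4,5,6$ & no & five points on a line and one off it\\
\hline
\end{tabular}
\end{center}
The last ideal contains $xy$ but not $y^3$.
\end{ex}

To pass from a scheme to a staircase, we contract a general embedding of $Z$ in $\A^n$ to the origin. The limit is defined by a homogeneous ideal. The main point is that this ideal is preserved by every vector field with quadratic coefficients. A second degeneration makes it monomial. Our proof of the main point differentiates a polynomial with respect to the position of the scheme. This device goes back to Terracini's lemma, and it is used for related questions in \cite{Xu,EKL,CM}. The passage to a Borel-fixed ideal is also classical \cite{Ga}.

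\begin{thm}[Hilbert functions of general embeddings]\label{thm:hilbert}
The functions $H_Z$, where $Z$ ranges over the finite schemes that embed in $\PP^n$, are exactly the functions $H_E$, where $E$ ranges over the steep staircases in $n$ variables.
\end{thm}

This does not compute $H_Z$ for a given $Z$, a task which includes the Segre--Harbourne--Gimigliano--Hirschowitz problem. It does reduce extremal questions about $H_Z$ to counting lattice points. Let $\alpha(Z)$ be the least degree of a hypersurface containing a general embedding of $Z$.

\begin{thm}[Sharp interpolation theorem]\label{thm:main}
Let $Z$ be a finite scheme of length $\ell$ that embeds in $\PP^n$.
\begin{enumerate}
\item If $d\ge0$ and $\ell<b(n,d)$, then $Z$ imposes independent conditions in degree $d$.
\item We have $\reg(Z)\le (2^{n-1}\,n!\,\ell)^{1/n}$.
\item We have $\reg(Z)\le 2\alpha(Z)$.
\end{enumerate}
The bound in (1) is optimal for all $n$ and $d$, and the constants in (2) and (3) are optimal for all $n$.
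\end{thm}

In the plane we get $\reg(Z)\le2\sqrt\ell$, so the best coefficient in Shustin's bound is $2$. The first values of the threshold $b(n,d)$ are the following.
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$d$&$1$&$2$&$3$&$4$&$5$&$6$\\
\hline
$n=2$&$4$&$6$&$9$&$12$&$16$&$20$\\
$n=3$&$5$&$8$&$14$&$20$&$30$&$40$\\
$n=4$&$6$&$10$&$20$&$30$&$50$&$70$\\
\hline
\end{tabular}
\end{center}
The same bounds hold at the general point of every irreducible component of the Hilbert scheme of points (Corollary~\ref{coro:hilb}). Part (1) extends to any linear system that generates $d$-jets at one point of a smooth complex variety (Corollary~\ref{coro:variety}).

Since the work of Dusa McDuff and Leonid Polterovich \cite{MP}, interpolation has been a source of symplectic packings. Fat points give balls, and our theorem gives access to other shapes. For $\Omega\subset\R^n_{\ge0}$ put
\[X_\Omega\coloneqq\{w\in\C^n:(|w_1|^2,\ldots,|w_n|^2)\in\Omega\}.\]
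This is a \emph{concave toric domain} if $\Omega$ is nonempty and compact and $\R^n_{\ge0}\setminus\Omega$ is convex. The ellipsoids $\mathcal E(a_1,\ldots,a_n)=\{\sum|w_i|^2/a_i\le1\}$ are examples. Let $B\subset\C^n$ be the open unit ball.

\begin{thm}[Sharp volume threshold]\label{thm:symplectic}
A finite disjoint union of concave toric domains of total volume less than $2^{1-n}\vol(B)$ embeds symplectically into $B$. The constant $2^{1-n}$ is optimal, already for a single ellipsoid.
\end{thm}

Thus $\mathcal E(a_1,\ldots,a_n)$ embeds into $\mathcal E(c,\ldots,c)$ as soon as $c>2^{1-1/n}(a_1\cdots a_n)^{1/n}$. For $n=2$ the theorem follows from the complete criteria of \cite{MS,CG}. For unions of balls a finer criterion is proposed in \cite{SY}, and we claim no novelty in these two cases. For ellipsoids in higher dimensions, the constructions of \cite{Sc,Gu} give embeddings up to a factor depending on $n$, and sufficiently elongated ellipsoids fill the ball \cite{BH}. Theorem~\ref{thm:symplectic} identifies the best factor valid for all ellipsoids.

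\section{Preliminaries and notation}

\subsection{Notation}
Throughout the paper we write
\begin{itemize}
\item $S=k[x_1,\ldots,x_n]$, $\m=(x_1,\ldots,x_n)$ and $\partial_i=\partial/\partial x_i$,
\item $S_d$ for the forms of degree $d$ and $S_{\le d}$ for the polynomials of degree at most $d$,
\item $T_d=T\cap S_d$ for a homogeneous ideal $T$,
\item $R$ for the coordinate ring of $Z$, so that $\dim_kR=\ell$,
\item $\ev_f\colon S\to R$, $P\mapsto P(f)$, for a tuple $f=(f_1,\ldots,f_n)\in R^n$,
\item $R_d(f)=\ev_f(S_{\le d})$, with $R_{-1}(f)=0$.
\end{itemize}

\subsection{Embeddings of finite schemes}
A morphism $Z\to\A^n$ is a tuple $f\in R^n$, and it is an embedding exactly when $\ev_f$ is surjective. If $R_d(f)=R_{d+1}(f)$ for some $d\ge0$, then this space is the whole image of $\ev_f$. Hence $f$ is an embedding if and only if $R_{\ell-1}(f)=R$, which is an open condition on the affine space $R^n$.

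\begin{df}
An embedding $f$ is \emph{general} if $\dim R_d(f)\ge\dim R_d(f')$ for all $f'\in R^n$ and all $d$.
\end{df}

Only the degrees $d<\ell$ matter, so the general embeddings form a dense open subset of $R^n$. Every finite subscheme of $\PP^n$ lies in an affine chart, in which forms of degree $d$ become the elements of $S_{\le d}$. Therefore
\[H_Z(d)=\dim R_d(f)\qquad\text{for every general embedding }f.\]

\subsection{Useful results}
We record three standard facts. The first is the linear algebra behind Terracini's lemma.

\begin{lm}\label{lm:rank}
Let $\phi_t\colon U\to W$ be linear maps between finite dimensional $k$-vector spaces, depending polynomially on $t\in k$. Assume that $\operatorname{rk}\phi_t\le\operatorname{rk}\phi_0$ for all $t$. Then the derivative $\phi'_0$ maps $\ker\phi_0$ into $\operatorname{im}\phi_0$.
\end{lm}
\begin{proof}
Choose $u_1,\ldots,u_r$ mapping to a basis of $\operatorname{im}\phi_0$, and let $u\in\ker\phi_0$. The vectors
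\[\phi_t(u_1),\ \ldots,\ \phi_t(u_r),\ t^{-1}\phi_t(u)\]
depend polynomially on $t$. They are linearly dependent for every $t\ne0$, and hence also for $t=0$.
\end{proof}

\begin{thm}[{Borel's fixed point theorem, \cite[Theorem 10.4]{Bo}}]\label{thm:borel}
A connected solvable linear algebraic group acting on a nonempty projective variety over $k$ has a fixed point.
\end{thm}

The last fact is needed only in Section~\ref{section:symplectic}.

\begin{lm}[{Regularized maximum, \cite[Lemma I.5.18]{De}}]\label{lm:max}
There is a smooth convex function $\widetilde\max\colon\R^2\to\R$, nondecreasing in each variable, such that $\widetilde\max(a+t,b+t)=\widetilde\max(a,b)+t$ for all $t$, and $\widetilde\max(a,b)=\max(a,b)$ if $|a-b|\ge1$. If $u$ and $v$ are smooth and strictly plurisubharmonic, then so is $\widetilde\max(u,v)$.
\end{lm}

\section{Homogeneous limit and monomial limit}\label{section:limits}

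In this section we attach a steep staircase to a finite scheme. We do this by two degenerations, both of which preserve the Hilbert function.

\subsection{The homogeneous limit}
Fix a general embedding $f$ of $Z$, and let $I=\ker\ev_f$. Let $T_d$ be the image of $I\cap S_{\le d}$ under the projection $S_{\le d}\to S_d$. Then $T=\bigoplus_dT_d$ is the ideal of top degree forms of $I$. Geometrically, it defines the limit of the embeddings $tf$ as $t\to0$. We call $T$ the \emph{homogeneous limit} of $f$.

\begin{lm}\label{lm:limit}
We have $\dim S_d/T_d=H_Z(d)-H_Z(d-1)$ for all $d\ge0$. Furthermore, $I$ is generated by polynomials of degree at most $\reg(Z)$.
\end{lm}
\begin{proof}
The surjection $S_d\to R_d(f)/R_{d-1}(f)$ has kernel $T_d$, which gives the first claim. In particular $T_r=S_r$ for $r=\reg(Z)$. So every monomial of degree $r$ is the top form of an element of $I\cap S_{\le r}$. Subtracting multiples of these elements lowers the degree of any polynomial of degree greater than $r$, and the second claim follows by induction on the degree.
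\end{proof}

\begin{df}\label{df:steepideal}
A proper homogeneous ideal $T\subset S$ of finite colength is \emph{steep} if
\[\m^2\,\partial_iP\subset T\qquad\text{for all }P\in T\text{ and }i=1,\ldots,n.\]
\end{df}

\begin{prop}\label{prop:steep}
The homogeneous limit of a general embedding is steep.
\end{prop}
\begin{proof}
By Lemma~\ref{lm:limit} the ideal $T$ has colength $\ell$. Let $P_d\in T_d$, and choose $P\in I\cap S_{\le d}$ whose component of degree $d$ is $P_d$. Let $q\in S_2$. It suffices to show that $q\,\partial_iP_d\in T_{d+1}$.

Deform the embedding to
\[f^t\coloneqq\bigl(f_1,\ldots,f_{i-1},\,f_i+t\,q(f),\,f_{i+1},\ldots,f_n\bigr)\in R^n,\]
and let $\phi_t\colon S_{\le d}\to R$ be evaluation at $f^t$. As $f$ is general, the rank of $\phi_t$ is maximal at $t=0$. Since $P\in\ker\phi_0$, Lemma~\ref{lm:rank} gives
\[(q\,\partial_iP)(f)=\phi_0'(P)\in R_d(f).\]
Thus there is $Q\in S_{\le d}$ with $q\,\partial_iP-Q\in I$. This polynomial has degree at most $d+1$, and its component of degree $d+1$ is $q\,\partial_iP_d$.
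\end{proof}

The defining property of a steep ideal can be iterated.

\begin{lm}\label{lm:iterate}
Let $T$ be a steep ideal and $P\in T$. Then $\m^{2|\gamma|}\,\partial^\gamma P\subset T$ for every multi-index $\gamma$.
\end{lm}
\begin{proof}
We use induction on $j=|\gamma|$, the case $j=0$ being clear. Put $Q=\partial^\gamma P$ and assume $\m^{2j}Q\subset T$. For $p\in S_{2j}$ and $q\in S_2$ we have
\[qp\,\partial_iQ=q\,\partial_i(pQ)-(q\,\partial_ip)\,Q.\]
The first term on the right lies in $T$ because $pQ\in T$ and $T$ is steep. The second lies in $T$ because $q\,\partial_ip\in\m^{2j}$. The products $qp$ generate $\m^{2j+2}$.
\end{proof}

\subsection{The monomial limit}

\begin{prop}\label{prop:monomial}
For every steep ideal $T$ there is a steep staircase $E$ such that $\dim(T_E)_d=\dim T_d$ for all $d$. Conversely, if $E$ is a steep staircase, then $T_E$ is a steep ideal.
\end{prop}
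\begin{proof}
Choose $r$ with $T_r=S_r$. The steep ideals $T'$ with the same graded dimensions as $T$ form a subset
\[Y\subset\prod_{d=0}^{r}\operatorname{Gr}(\dim T_d,S_d).\]
It is defined by the conditions $x_iT'_d\subset T'_{d+1}$ and $x_jx_l\,\partial_iT'_d\subset T'_{d+1}$ for $d<r$ and all $i,j,l$. So $Y$ is closed, and it is nonempty. Linear substitutions preserve the space of linear forms and the space of vector fields with coefficients in $S_2$. Hence they preserve $Y$.

By Theorem~\ref{thm:borel}, some $T'\in Y$ is fixed by all invertible substitutions $x_i\mapsto\sum_{j\le i}c_{ij}x_j$. The diagonal substitutions show that $T'$ is monomial, say $T'=T_E$. Differentiating the substitution $x_i\mapsto x_i+tx_j$ shows that $T_E$ is preserved by $x_j\partial_i$ for $j<i$. It is also preserved by $x_n^2\partial_i$, since it is steep. In characteristic zero these operators perform the two moves of Definition~\ref{df:staircase}, up to nonzero scalars. So $E$ is steep.

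Conversely, let $E$ be steep. In a monomial of $T_E$ we may replace a factor $x_i$ by $x_n^2$, and then replace $x_n^2$ by any $x_jx_l$ using the first move at most twice. Thus $T_E$ is preserved by every $x_jx_l\,\partial_i$.
\end{proof}

\section{From staircases to finite schemes}

Section~\ref{section:limits} produces a steep staircase from a scheme. To go back, we show that the scheme defined by a steep ideal has only one position in $\A^n$, up to affine transformations.

\begin{prop}\label{prop:rigid}
Let $T$ be a steep ideal and $Z=\Spec S/T$. After an affine change of coordinates, every embedding of $Z$ in $\A^n$ has ideal $T$. In particular, $H_Z(d)=\sum_{j\le d}\dim S_j/T_j$.
\end{prop}
\begin{proof}
Let $\mathfrak n$ be the maximal ideal of $R=S/T$, and let $f\in R^n$ be an embedding. After a translation, all $f_i$ lie in $\mathfrak n$. The tuples $f$ and $x$ define two surjections $k^n\to\mathfrak n/\mathfrak n^2$, and any two such surjections differ by an element of $\operatorname{GL}_n(k)$. So after a linear change of coordinates, $f_i$ is the class of $x_i+g_i$ with $g_i\in\m^2$.

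For $P\in T$, Taylor's formula and Lemma~\ref{lm:iterate} give
\[P(x+g)=\sum_\gamma\frac{g^\gamma}{\gamma!}\,\partial^\gamma P\in T.\]
Hence $T\subset\ker\ev_f$. Both ideals have colength $\dim R$, so they are equal. The last claim follows because affine changes of coordinates preserve $S_{\le d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hilbert}]
Given $Z$, Lemma~\ref{lm:limit} and Propositions~\ref{prop:steep} and~\ref{prop:monomial} yield a steep staircase $E$ with $H_E=H_Z$. Given a steep staircase $E$, Propositions~\ref{prop:monomial} and~\ref{prop:rigid} show that $Z=\Spec S/T_E$ has $H_Z=H_E$.
\end{proof}

In the plane the answer takes a purely numerical form.

\begin{coro}
Let $n=2$. A sequence $(h_d)_{d\ge0}$ equals $(H_Z(d)-H_Z(d-1))_{d\ge0}$ for some $Z$ if and only if it has the form
\[(1,2,\ldots,\alpha,h_\alpha,h_{\alpha+1},\ldots,h_e,0,0,\ldots)\quad\text{with}\quad \alpha\ge h_\alpha>h_{\alpha+1}>\cdots>h_e>0.\]
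Here $\alpha\ge1$, and the list $h_\alpha,\ldots,h_e$ may be empty.
\end{coro}
\begin{proof}
A set of monomials of degree $d$ is closed under the first move exactly when it has the form $\{x_1^ax_2^{d-a}:h_d\le a\le d\}$, where $0\le h_d\le d+1$. Let $\alpha$ be the first degree in which this set is nonempty. For $d\ge\alpha$, closure under multiplication by the variables means $h_{d+1}\le h_d$. Closure under the second move as well means $h_{d+1}\le\max(h_d-1,0)$. Now apply Theorem~\ref{thm:hilbert}.
\end{proof}

\section{The sharp interpolation theorem}

We first deduce the two corollaries announced in the introduction, and then prove Theorem~\ref{thm:main}.

\begin{coro}\label{coro:hilb}
The general member of every irreducible component of $\Hilb^\ell(\PP^n)$ has the Hilbert function of a steep staircase. Its ideal has regularity at most $(2^{n-1}n!\,\ell)^{1/n}$.
\end{coro}
\begin{proof}
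Let $Y$ be a component. A general member $Z$ of $Y$ lies on no other component, and by semicontinuity its Hilbert function is maximal among the members of $Y$. Choose an affine chart containing $Z$. The embeddings of $Z$ in this chart form an irreducible variety, whose image in the Hilbert scheme contains $[Z]$ and therefore lies in $Y$. So the given embedding of $Z$ is general, and Theorems~\ref{thm:hilbert} and~\ref{thm:main} apply.
\end{proof}

\begin{coro}\label{coro:variety}
Let $k=\C$, let $X$ be a smooth irreducible variety of dimension $n$, and let $V$ be a finite dimensional space of sections of a line bundle on $X$. Assume that $V$ generates $d$-jets at some point. Then a general embedding of $Z$ in $X$ imposes at least $H_Z(d)$ conditions on $V$. In particular, these conditions are independent if $\ell<b(n,d)$.
\end{coro}
\begin{proof}
The scheme of morphisms $Z\to X$ is a product of bundles over $X$ with affine spaces as fibers, one for each point of $Z$. It is thus irreducible, and it suffices to find one embedding with the stated property.

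Take analytic coordinates $x$ and a trivialization of the bundle at the given point. For $|\beta|\le d$ there are sections $s_\beta=x^\beta+O(|x|^{d+1})$ in $V$. Let $f$ be a general embedding of $Z$ in $\C^n$. For small $t\ne0$ the tuple $tf$ defines an embedding of $Z$ in $X$, and
\[t^{-|\beta|}s_\beta(tf)\longrightarrow f^\beta\quad\text{in $R$ as }t\to0.\]
The limits span a space of dimension $H_Z(d)$. Hence the $s_\beta(tf)$ span a space of at least this dimension for small $t$.
\end{proof}

\subsection{The smallest steep staircase reaching a given degree}
Give the monomial $x^\beta$ the \emph{weight}
\[\operatorname{wt}(\beta)\coloneqq2\beta_1+\cdots+2\beta_{n-1}+\beta_n.\]

\begin{lm}\label{lm:weight}
If a steep staircase $E$ contains a monomial of degree $e$, then it contains every monomial of weight at most $e$.
\end{lm}
\begin{proof}
Suppose that $x^\beta\in T_E$ and $\operatorname{wt}(\beta)\le e$. Replacing each factor $x_i$ with $i<n$ by $x_n^2$, one at a time, gives $x_n^{\operatorname{wt}(\beta)}\in T_E$. Hence $x_n^e\in T_E$. By the first move, $T_E$ then contains all monomials of degree $e$, a contradiction.
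\end{proof}

\begin{lm}\label{lm:count}
For $d\ge0$, the number of monomials of weight at most $d+1$ is $b(n,d)$. Moreover,
\[b(n,d)\ge\frac{(d+2)^n}{2^{n-1}\,n!}.\]
\end{lm}
\begin{proof}
If $\beta_n=2c$, the condition on the weight reads $\beta_1+\cdots+\beta_{n-1}+c\le\lceil d/2\rceil$. If $\beta_n=2c+1$, it reads $\beta_1+\cdots+\beta_{n-1}+c\le\lfloor d/2\rfloor$. These two cases give the two terms of \eqref{eq:b}.

The simplex $\{\mu\in\R^n_{\ge0}:\operatorname{wt}(\mu)<d+2\}$ has volume $(d+2)^n/(2^{n-1}n!)$. Rounding down the coordinates of one of its points gives a lattice point of weight at most $d+1$. So the simplex is covered by $b(n,d)$ unit cubes.
\end{proof}

\subsection{Proof of the sharp interpolation theorem}
Let $E$ be a steep staircase with $H_E=H_Z$. It has $\ell$ elements. If $H_Z(d)<\ell$, then $E$ contains a monomial of degree at least $d+1$. Lemmas~\ref{lm:weight} and~\ref{lm:count} then give $\ell\ge b(n,d)$. This proves (1).

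Let $r=\reg(Z)$. Statement (2) is clear for $r=1$. If $r\ge2$, then $H_Z(r-2)<\ell$, and therefore
\[\ell\ge b(n,r-2)\ge\frac{r^n}{2^{n-1}\,n!}.\]

For (3), put $\alpha=\alpha(Z)$. The homogeneous limit $T$ of a general embedding contains a nonzero form of degree $\alpha$. Some partial derivative of order $\alpha$ of this form is a nonzero constant, so $\m^{2\alpha}\subset T$ by Lemma~\ref{lm:iterate}. Lemma~\ref{lm:limit} now gives $H_Z(2\alpha-1)=\ell$.

It remains to check optimality. A fat point of multiplicity $m$ has length $\binom{n+m-1}{n}$. Two fat points of multiplicities $\lceil d/2\rceil+1$ and $\lfloor d/2\rfloor+1$ thus have total length $b(n,d)$. In any position they contain a collinear subscheme of length $d+2$, which imposes only $d+1$ conditions in degree $d$. So (1) cannot be improved. Two fat points of the same multiplicity $m$ have $\reg(Z)\ge2m$ for the same reason. They have $\alpha(Z)=m$, as one sees from the $m$-th power of a linear form vanishing at both. Hence equality holds in (3). Their length is asymptotic to $2m^n/n!$, so the ratio of the two sides of (2) tends to $1$ as $m\to\infty$. \qed

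\begin{rmk}
The assumption on the characteristic is needed. In characteristic $2$, let $R=k[x_1,\ldots,x_4]/(x_1^2,\ldots,x_4^2)$. Every element of its maximal ideal has square zero. So every embedding of $\Spec R$ in $\PP^4$ imposes at most $1+4+6+4=15$ conditions on cubics, although $\ell=16<20=b(4,3)$.
\end{rmk}

\section{Symplectic embeddings}\label{section:symplectic}

We now take $k=\C$ and prove Theorem~\ref{thm:symplectic}. The interpolation theorem provides a plurisubharmonic function with prescribed toric singularities and slow growth. We replace each singularity by a toric K\"ahler potential and apply Moser's theorem. This way of turning sections into symplectic embeddings follows \cite{MP} and, for the gluing by a maximum, \cite{WN}.

We normalize the standard form on $\C^n$ as
\[\omega_0=\ddb\sum|w_i|^2=\sum d\mu_i\wedge d\vartheta_i,\qquad \mu_i=|w_i|^2,\quad\vartheta_i=\arg w_i.\]
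If a smooth function $u$ on $(\C^\times)^n$ depends only on the variables $y_i=\log|z_i|^2$, then
\begin{equation}\label{eq:toric}
\ddb u=\sum d\Bigl(\frac{\partial u}{\partial y_i}\Bigr)\wedge d\arg z_i.
\end{equation}

\subsection{The local model}
By a \emph{Newton polyhedron} we mean a set $\Pi=\operatorname{Conv}(A)+\R^n_{\ge0}$, where $A$ is a finite set of nonzero rational points of $\R^n_{\ge0}$ meeting every coordinate axis. We can write
\[\Pi=\{\beta\in\R^n_{\ge0}:\lambda_1(\beta)\ge1,\ldots,\lambda_m(\beta)\ge1\},\]
where the $\lambda_j$ are linear forms with positive coefficients. For $0<\theta<1$ put
\[\Omega(\Pi,\theta)\coloneqq\{\mu\in\R^n_{\ge0}:\min_j\lambda_j(\mu)\le\theta\}.\]
This is a finite union of compact simplices of dimension $n$. Finally, put
\[\varphi_\Pi(z)\coloneqq\log\max_\beta\,|z_1|^{2\beta_1}\cdots|z_n|^{2\beta_n},\]
where $\beta$ runs over the vertices of $\Pi$.

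\begin{lm}\label{lm:local}
Let $\Omega=\Omega(\Pi,\theta)$, and let $\delta,C>0$. There are a smooth strictly plurisubharmonic function $u$ on $\C^n$ and a symplectomorphism $\Phi\colon(\C^n,\omega_0)\to(\C^n,\ddb u)$ fixing the origin, such that
\begin{enumerate}
\item $\Phi(X_\Omega)$ lies in the open polydisc of radius $\delta$,
\item $u\le-C$ on the closed unit polydisc,
\item $u\ge\varphi_\Pi+C$ on $\Phi(X_\Omega)$.
\end{enumerate}
\end{lm}
\begin{proof}
We begin with a positive convex function whose tangent planes over $\Omega$ are negative on $\Pi$. Fix $M>m/(1-\theta)$ and let $g(s)=e^{-Ms}(1-M+Ms)$. Since $g'(s)=M^2(1-s)e^{-Ms}$, the function $g$ increases for $s\le1$ and has maximum $g(1)=e^{-M}$. By the choice of $M$,
\[g(\theta)+(m-1)e^{-M}\le e^{-M\theta}\bigl(m-M(1-\theta)\bigr)<0.\]
Write the left hand side as $-2\eta$, and set
\[F(\mu)\coloneqq\eta+\sum_{j=1}^me^{-M\lambda_j(\mu)}.\]
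The function $F$ is smooth and convex, $F\ge\eta$, and its first partial derivatives are negative and bounded on $\R^n_{\ge0}$. For $\mu\in\Omega$ and $\beta\in\Pi$, all $\lambda_j(\beta)$ are at least $1$ and some $\lambda_j(\mu)$ is at most $\theta$. Hence
\begin{equation}\label{eq:tangent}
F(\mu)+\langle\nabla F(\mu),\beta-\mu\rangle\le\eta+\sum_jg(\lambda_j(\mu))\le-\eta.
\end{equation}

Let $G_0(\mu)=\sum(\mu_i\log\mu_i-\mu_i)$ and $G=G_0+\tau F$, where $\tau>0$ will be large. Define $z=\Phi(w)$ by
\[z_i=w_i\exp\bigl(\tfrac{\tau}{2}\,\partial_iF(\mu)\bigr).\]
On the torus this means $y=\nabla G(\mu)$ and $\arg z_i=\vartheta_i$. The real Jacobian determinant of $\Phi$ is
\[\exp\Bigl(\tau\sum_i\partial_iF\Bigr)\cdot\det\bigl(\operatorname{Id}+\tau\operatorname{diag}(\mu)\operatorname{Hess}F\bigr).\]
This formula follows from polar coordinates on the torus, and holds everywhere by continuity. The determinant is positive, because a product of two positive semidefinite matrices has nonnegative eigenvalues. The map $\Phi$ is also proper, since $\nabla F$ is bounded. So it is a covering of $\C^n$, and hence a diffeomorphism.

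Define $u$ by
\[u(\Phi(w))\coloneqq\sum_i\mu_i+\tau\bigl(\langle\mu,\nabla F(\mu)\rangle-F(\mu)\bigr).\]
This is a smooth function on $\C^n$. On the torus it equals $\langle\mu,y\rangle-G(\mu)$, the Legendre transform of $G$. Thus $u$ is convex in $y$ and $\partial u/\partial y_i=\mu_i$. By \eqref{eq:toric} and continuity, $u$ is plurisubharmonic and $\Phi^*(\ddb u)=\omega_0$ on all of $\C^n$. As this form is nondegenerate, $u$ is strictly plurisubharmonic.

We check the three properties for large $\tau$. The first holds because each $\partial_iF$ has a negative maximum on the compact set $\Omega$. By continuity of $u$ and $e^{\varphi_\Pi}$, it suffices to check the other two on the torus. On the unit polydisc all $y_i$ are nonpositive, so
\[u\le-G(\mu)\le n-\tau\eta.\]
For $\mu\in\Omega$ and a vertex $\beta$ of $\Pi$, inequality \eqref{eq:tangent} and the convexity of $G_0$ give
\[u-\langle\beta,y\rangle=-G(\mu)-\langle\nabla G(\mu),\beta-\mu\rangle\ge\tau\eta-G_0(\beta).\]
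There are finitely many vertices, so (2) and (3) hold once $\tau$ is large.
\end{proof}

\subsection{Proof of the sharp volume threshold}
Let $X_{\Omega_1},\ldots,X_{\Omega_s}$ be the given domains. Since $\vol(X_\Omega)/\vol(B)=n!\vol(\Omega)$, the hypothesis says that $2^{n-1}n!\sum_\nu\vol(\Omega_\nu)<1$. The construction has four steps.

\begin{enumerate}
\item \emph{Approximation by polyhedra.} The complement of $\Omega_\nu$ in $\R^n_{\ge0}$ is convex and contains all points of large norm. Hence it is stable under adding vectors of $\R^n_{\ge0}$, and it does not contain the origin. The Newton polyhedra generated by finite sets of its rational points lie inside it and exhaust its interior. So we can choose Newton polyhedra $\Pi_\nu$, disjoint from $\Omega_\nu$, with
\begin{equation}\label{eq:covolume}
2^{n-1}n!\sum_\nu\vol(\R^n_{\ge0}\setminus\Pi_\nu)<1.
\end{equation}
By compactness there is $\theta<1$ such that $\Omega_\nu\subset\Omega(\Pi_\nu,\theta)$ for all $\nu$. It is enough to embed the domains $X_{\Omega(\Pi_\nu,\theta)}$.

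\item \emph{Interpolation.} For a large integer $N$, let $\mathfrak a_\nu\subset\C[z_1,\ldots,z_n]$ be the ideal spanned by the monomials with exponent in $N\Pi_\nu$. It lies in the square of the maximal ideal of the origin. Let
\[Z\coloneqq\coprod_\nu\Spec\C[z]/\mathfrak a_\nu.\]
Its length is asymptotic to $N^n\sum_\nu\vol(\R^n_{\ge0}\setminus\Pi_\nu)$. By \eqref{eq:covolume} and Theorem~\ref{thm:main}(2), we can fix $N$ so that $r\coloneqq\reg(Z)<N$. Choose a general embedding of $Z$ in $\C^n$, with support $p_1,\ldots,p_s$. By Lemma~\ref{lm:limit}, its ideal is generated by polynomials $Q_j$ of degree at most $r$. For $0<c<1-r/N$ set
\[\psi(x)\coloneqq\frac1N\log\sum_j|Q_j(x)|^2+c\log(1+|x|^2).\]
This function is smooth and strictly plurisubharmonic away from the $p_\nu$, and
\begin{equation}\label{eq:growth}
\psi(x)-\log(1+|x|^2)\longrightarrow-\infty\quad\text{as }|x|\to\infty.
\end{equation}

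\item \emph{Inserting the local models.} The embedding of $\Spec\C[z]/\mathfrak a_\nu$ lifts to a polynomial map $\C^n\to\C^n$. Its differential at the origin is invertible, as the scheme has a tangent space of dimension $n$. We may therefore use $z$ as holomorphic coordinates at $p_\nu$, and in these coordinates the $Q_j$ lie in $\mathfrak a_\nu$. Choose disjoint closed coordinate polydiscs $D_\nu$ of radius $\delta<1$. On $D_\nu$, every monomial $z^\beta\in\mathfrak a_\nu$ satisfies $|z^\beta|^2\le\exp(N\varphi_{\Pi_\nu})$. Hence for a large constant $C$,
\[\psi\le\varphi_{\Pi_\nu}+C-2\ \text{ on }D_\nu,\qquad\psi\ge-C+2\ \text{ on }\partial D_\nu.\]
Let $u_\nu$ and $\Phi_\nu$ be given by Lemma~\ref{lm:local}, and let $K_\nu=\Phi_\nu(X_{\Omega(\Pi_\nu,\theta)})\subset D_\nu$. Then $u_\nu\ge\psi+2$ on $K_\nu$, which contains $p_\nu$, and $\psi\ge u_\nu+2$ on $\partial D_\nu$.

Let $\Psi$ be $\widetilde\max(\psi,u_\nu)$ on $D_\nu$ and $\psi$ elsewhere. By Lemma~\ref{lm:max}, it equals $u_\nu$ near $K_\nu$ and $\psi$ near $\partial D_\nu$. So $\Psi$ is smooth and strictly plurisubharmonic on $\C^n$.

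\item \emph{Identification with the ball.} Set
\[\Psi'\coloneqq\widetilde\max\bigl(\Psi,\ \log(1+|x|^2)-C'\bigr).\]
For large $C'$ this equals $\Psi$ on every $D_\nu$. Hence the $\Phi_\nu$ embed our domains disjointly into $(\C^n,\omega)$, where $\omega=\ddb\Psi'$. By \eqref{eq:growth}, the function $\Psi'-\log(1+|x|^2)+C'$ has compact support. So $\omega$ differs from $\omega_{\mathrm{FS}}=\ddb\log(1+|x|^2)$ by the differential of a compactly supported $1$-form. All convex combinations of these two forms are K\"ahler, and Moser's argument gives $(\C^n,\omega)\cong(\C^n,\omega_{\mathrm{FS}})$. Finally, by \eqref{eq:toric}, the map $x\mapsto x/\sqrt{1+|x|^2}$ is a symplectomorphism from $(\C^n,\omega_{\mathrm{FS}})$ onto $(B,\omega_0)$.
\end{enumerate}

For optimality we use the $n$-th Ekeland--Hofer capacity. It shows that $\mathcal E(a,\ldots,a,2a)$ does not embed symplectically into $B$ when $a>1/2$; see \cite{EH} or \cite[Chapter 1]{Sc}. The volume of this ellipsoid is $2a^n\vol(B)$, which tends to $2^{1-n}\vol(B)$ as $a\to1/2$. \qed

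\end{document}
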